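\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{Completely positive entropy and the Bernoulli property\\ for algebraic actions of amenable groups}
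\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rudolph and Schmidt proved that an action of $\Z^d$ by automorphisms of a compact abelian group is Bernoulli whenever it has completely positive entropy. We show that this theorem fails for amenable groups. Nested linear horseshoes give, over lamplighter groups and many others, uncountably many non-isomorphic expansive counterexamples of each finite positive entropy. Over a finitely presented metabelian group there is a counterexample of finite type, defined by two parity checks of length four. We also prove that an algebraic action of an amenable group is Bernoulli if and only if it has specification in the mean. It follows that the Rudolph--Schmidt theorem does hold for expansive actions of polycyclic-by-finite groups, and that principal actions with a square summable inverse are Bernoulli over every amenable group.
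\end{abstract}

\section{Introduction}

Automorphisms of compact abelian groups preserve Haar measure, and their measure-theoretic structure is unusually well understood. Katznelson \cite{Kat} proved that ergodic toral automorphisms are Bernoulli. Lind \cite{Lind77} and Miles and Thomas \cite{MT} extended this to all compact metrizable abelian groups. For several commuting automorphisms ergodicity no longer suffices, since even a mixing action may have zero entropy. The evident necessary condition is \emph{completely positive entropy} (CPE): every non-trivial factor has positive entropy. Rudolph and Schmidt \cite{RS} proved that this condition is sufficient for algebraic $\Z^d$-actions. Thus the non-Bernoulli CPE systems of Ornstein and Shields \cite{OS} and the non-Bernoulli CPE Markov random field of Hoffman \cite{Hof} have no algebraic counterparts over $\Z^d$.

Ornstein and Weiss \cite{OW87} extended entropy theory and the isomorphism theory of Bernoulli shifts to amenable groups. This raises the following question, which to our knowledge has remained open.

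\begin{question}
Is every algebraic action of a countable amenable group with completely positive entropy Bernoulli?
\end{question}

We divide it into three more precise questions.
\begin{itemize}
\item Is entropy a complete isomorphism invariant for algebraic actions with CPE?
\item Does CPE imply the Bernoulli property at least when the action is expansive and both the group and the dual module are finitely presented?
\item If not, which property of an algebraic action is equivalent to the Bernoulli property?
\end{itemize}

Few cases are known beyond $\Z^d$; see \cite{LS15} for the Heisenberg group. Chung and Li \cite{CL} showed that, for expansive algebraic actions of polycyclic-by-finite groups, CPE is equivalent to density of the homoclinic group and to weak specification. Lind and Schmidt \cite{LS22} found Bernoulli principal actions of certain non-commutative groups. Hayes \cite{Hay} proved the Bernoulli property for certain lopsided and harmonic principal actions of left-orderable amenable groups. In the negative direction, Meyerovitch \cite{Mey} constructed an expansive algebraic action of an amenable group with positive entropy and no non-zero homoclinic point. Austin, Bowen and Shriver \cite{ABS} constructed a non-Bernoulli algebraic subshift with completely positive sofic entropy, but their acting group is not amenable.

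In this article we answer the first two questions in the negative, and we answer the third for all countable amenable groups.

\section{Main results}

Throughout, $G$ is a countably infinite amenable group with identity $1$. An \emph{algebraic action} is an action of $G$ by continuous automorphisms of a compact metrizable abelian group $X$, equipped with its Haar probability measure. An action is \emph{Bernoulli} if it is measurably isomorphic to the shift on $(B^G,\nu^G)$ for a standard probability space $(B,\nu)$. The shift is $(gx)(s)=x(g^{-1}s)$.

For a prime $p$, a \emph{linear subshift} is a closed shift-invariant subgroup of $\F_p^G$. It is an expansive algebraic action. For an element $u=\sum_s u_s s$ of a group ring and a function $x$ on $G$, put
\[
(u*x)(g)=\sum_s u_s\,x(gs).
\]
Then $u*(v*x)=(uv)*x$, and $x\mapsto u*x$ commutes with the shift. The \emph{principal action} of $f\in\Z G$ is the shift on $X_f=\{x\in\T^G: f*x=0\}$, where $\T=\R/\Z$.

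\begin{definition}
We say that $G$ satisfies $(\mathrm H_p)$ if it contains a subgroup $\bigoplus_{i\ge1}\Z/q_i\Z$, where the $q_i$ are primes different from $p$, not necessarily distinct.
\end{definition}

A group containing an infinite direct sum of non-trivial finite groups satisfies $(\mathrm H_p)$ for all primes $p$ with at most one exception. Examples are the lamplighter groups, the finitary symmetric group and the first Grigorchuk group.

\begin{theoremx}\label{thmA}
Suppose $G$ satisfies $(\mathrm H_p)$. Let $\mathbf Z$ be any mixing measure-preserving action of $G$ on a standard probability space. Then for every $h\in(0,\log p)$ there is a linear subshift $X\subseteq\F_p^G$ such that
\begin{enumerate}
\item $X$ has entropy exactly $h$;
\item $X$ is mixing and has completely positive entropy;
\item $X$ is not a measurable factor of $\mathbf Z$.
\end{enumerate}
\end{theoremx}

\begin{corollary}\label{corA}
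Suppose $G$ satisfies $(\mathrm H_p)$. For every $h\in(0,\log p)$ there are uncountably many pairwise measurably non-isomorphic linear subshifts of $\F_p^G$ which have entropy $h$, have completely positive entropy and are not Bernoulli.
\end{corollary}

These subshifts are defined by infinitely many relations, whereas linear subshifts over $\Z^d$ are always of finite type. This difference does not account for the failure. Let
\[
L=(\Z/3\Z)^2\wr\Z^2 .
\]
Let $t_1,t_2$ be the standard generators of $\Z^2$, and let $c_1,c_2$ be the standard generators of the copy of $(\Z/3\Z)^2$ at the origin.

\begin{theoremx}\label{thmB}
Suppose $G$ contains $L$. Then the linear subshift of finite type
\[
X=\bigl\{x\in\F_2^G:\ x(g)+x(gc_i)+x(gt_i)+x(gc_it_i)=0\ \text{ for all } g\in G,\ i=1,2\bigr\}
\]
has completely positive entropy and is not a factor of any Bernoulli shift.
\end{theoremx}

\begin{remark}
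Every finitely generated metabelian group embeds in a finitely presented metabelian group \cite{Bau}. Hence $G$ can be taken finitely presented and metabelian in Theorem \ref{thmB}.
\end{remark}

\begin{corollary}\label{corB}
There are a finitely presented amenable group $G$ and $f\in\Z G$ such that the principal action $X_f$ has completely positive entropy and is not Bernoulli.
\end{corollary}

We turn to the third question. Given an algebraic action, fix any translation-invariant compatible metric $\rho\le1$ on $X$. For a finite set $F\subseteq G$ put $\rho_F(x,y)=\sum_{g\in F}\rho(g^{-1}x,g^{-1}y)$.

\begin{definition}\label{defMS}
The action has \emph{mean specification} if for every $\ve>0$ there is a finite set $K\subseteq G$, containing $1$, with the following property. Whenever $F_1,\dots,F_m$ are finite sets with $F_1K,\dots,F_mK$ pairwise disjoint, and $x_1,\dots,x_m\in X$, there is $y\in X$ with
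\begin{equation}\label{eqMS}
\sum_{i=1}^m\rho_{F_i}(y,x_i)\le\ve\sum_{i=1}^m|F_i|.
\end{equation}
It has \emph{weak specification} if one can always achieve $\rho(g^{-1}y,g^{-1}x_i)\le\ve$ for all $i$ and all $g\in F_i$.
\end{definition}

\begin{theoremx}\label{thmC}
An algebraic action of a countably infinite amenable group is Bernoulli if and only if it has mean specification.
\end{theoremx}

\begin{corollary}\label{corC}
The following algebraic actions are Bernoulli.
\begin{enumerate}
\item Every expansive algebraic action with completely positive entropy of an infinite polycyclic-by-finite group.
\item Every principal action $X_f$ of a countably infinite amenable group $G$ such that $fw=wf=1$ for some $w\in\ell^2(G,\R)$.
\end{enumerate}
\end{corollary}

Item (1) covers the expansive actions of the Heisenberg group, and by Theorem \ref{thmB} it does not extend to metabelian groups. Item (2) covers every $f$ invertible in $\ell^1(G)$ and every harmonic model with square summable Green function. In contrast with the amenable case of \cite{Hay}, it needs no order on $G$ and no condition on the shape of $f$.

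\begin{remark}
Our counterexamples use finite subgroups of unbounded order, and the action in Corollary \ref{corB} has infinite entropy. We do not decide whether CPE implies the Bernoulli property for all torsion-free amenable groups, for non-expansive actions of polycyclic groups, or for all principal actions of finite entropy.
\end{remark}

We now describe the method and its sources. The exact tuning of the entropy in Theorem \ref{thmA} adapts the bracketing in the nested-horseshoe mechanism of Hou, Lin, Tian, Yuan and Zhao \cite{HLTYZ}. They choose a decreasing sequence of horseshoes, and keep inside each one smaller horseshoes that bracket the target constraint. The limit has exactly the prescribed entropy, together with a property that no horseshoe has, namely unique ergodicity. Our horseshoes are linear: they are free concatenations of words of a linear code on a finite subgroup, and each is Bernoulli. A decreasing sequence of them imposes relations between ever more distant blocks. An increasing sequence inside it supplies homoclinic points, and hence CPE. The two sequences bracket the entropy.

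The main difficulty is that homoclinic points destroy the relations, while the relations must survive every measurable change of coordinates. We arrange that two distant blocks share an amount of information \emph{proportional to their size}, which is an isomorphism invariant. The proportion is the rate of a product of parity-check codes of growing lengths. The same product appears in Meyerovitch's example \cite{Mey}. There it is the subshift itself; here it describes the information that is copied from one block to another.

In Theorem \ref{thmB} two local rules produce all the scales at once. Finite percolation clusters take the place of the inner horseshoes, and the infinite cluster carries the shared information. The correspondence between lamplighter group rings and percolation is due to Lehner, Neuhauser and Woess \cite{LNW}, who used it to compute spectra.

The sufficiency in Theorem \ref{thmC} follows the almost block independence approach of Shields \cite{Shi} and of Rudolph and Schmidt \cite{RS}. The use of specification in the Bernoulli problem for a single automorphism goes back to Lind \cite{Lind79}.

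\subsection*{Organization of this article}
There are three parts, one for each main theorem. Section \ref{sec:pre1} introduces the invariant and the linear horseshoes, and Section \ref{sec:A} carries out the nested construction. Sections \ref{sec:pre2} and \ref{sec:B} treat the finite type and principal examples. Sections \ref{sec:pre3} and \ref{sec:C} prove the Bernoulli criterion and its corollary.

\part{Nested linear horseshoes}

\section{Preliminary}\label{sec:pre1}

\subsection{Entropy and homoclinic points}
An \emph{observable} of a measure-preserving action is a measurable function $\alpha$ with finitely many values. Write $\alpha_g(x)=\alpha(g^{-1}x)$ and $\alpha_F=(\alpha_g)_{g\in F}$. Let $H$ denote Shannon entropy. The entropy of $\alpha$ is $h(\alpha)=\lim_n H(\alpha_{F_n})/|F_n|$, where $(F_n)$ is a two-sided F{\o}lner sequence. The action has CPE if and only if $H(\alpha)>0$ implies $h(\alpha)>0$.

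The pseudometric $d(\alpha,\beta)=H(\alpha\mid\beta)+H(\beta\mid\alpha)$ on observables is separable, and
\begin{equation}\label{eqLip}
|H(\alpha_F)-H(\beta_F)|\le|F|\,d(\alpha,\beta).
\end{equation}
On a shift space, an observable is \emph{local} if it depends only on $x|_W$ for a finite set $W$. Then $\alpha_g$ depends only on $x|_{gW}$. Local observables are $d$-dense.

If $X$ is a linear subshift, then $x|_F$ is uniformly distributed on the vector space $X|_F$. Its metric and topological entropies are therefore both equal to
\[
h(X)=\lim_{n\to\infty}\frac{\dim X|_{F_n}}{|F_n|}\log p .
\]

The next lemma is standard, and we include its proof.

\begin{lemma}\label{lemCPE}
Let $X$ be a closed shift-invariant subgroup of $\F_p^G$ or $\T^G$ in which the finitely supported points are dense. Then $X$ is mixing and has completely positive entropy.
\end{lemma}

\begin{proof}
For finite $K\subseteq G$, let $\mathcal F_K$ be the $\sigma$-algebra generated by the coordinates outside $K$. An event belonging to every $\mathcal F_K$ is invariant under translation by the finitely supported points of $X$. Translation acts continuously on $L^2(X)$, so the event is invariant modulo null sets under all of $X$, and has measure $0$ or $1$. By the reverse martingale theorem, the action is mixing and $H(\beta\mid\mathcal F_K)\to H(\beta)$ as $K\nearrow G$, for every observable $\beta$.

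Let $H(\alpha)=4\ve>0$. Choose $\beta$, depending on $x|_W$ with $W$ finite, such that $d(\alpha,\beta)<\ve$. Choose $K$ with $H(\beta\mid\mathcal F_K)>H(\beta)-\ve$. Let $J$ be a finite symmetric set containing $1$ and $KW^{-1}$.

Given a finite set $F$, take $S\subseteq F$ maximal such that $g^{-1}g'\notin J$ for distinct $g,g'\in S$. Then $F\subseteq SJ$. For distinct $g,g'\in S$, the variable $\beta_{g'}$ depends only on coordinates outside $gK$. The chain rule gives $H(\beta_S)\ge|S|(H(\beta)-\ve)$, and by \eqref{eqLip},
\[
H(\alpha_F)\ge H(\alpha_S)\ge|S|\,(H(\alpha)-3\ve)\ge\ve|F|/|J|.
\]
Hence $h(\alpha)>0$.
\end{proof}

\subsection{An isomorphism invariant}
Write $I(\alpha_P;\alpha_Q)=H(\alpha_P)+H(\alpha_Q)-H(\alpha_{P\cup Q})$ for mutual information. If a random variable $\xi$ is both a function of $\alpha_P$ and a function of $\alpha_Q$, then
\begin{equation}\label{eqCommon}
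I(\alpha_P;\alpha_Q)\ge H(\xi).
\end{equation}

\begin{definition}
Let $P_k,Q_k\subseteq G$ be non-empty finite sets with $|P_k|=|Q_k|$. An action \emph{decouples along} $(P_k,Q_k)$ if every observable $\alpha$ satisfies
\begin{equation}\label{eqDec}
\lim_{k\to\infty}\frac{I(\alpha_{P_k};\alpha_{Q_k})}{|P_k|}=0 .
\end{equation}
\end{definition}

\begin{lemma}\label{lemDec}
Fix such a sequence $(P_k,Q_k)$.
\begin{enumerate}
\item If an action decouples along $(P_k,Q_k)$, then so does each of its factors.
\item It suffices to verify \eqref{eqDec} for a $d$-dense family of observables.
\item If each element of $G$ lies in only finitely many of the sets $P_k^{-1}Q_k$, then every Bernoulli shift decouples along $(P_k,Q_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Observables of a factor lift to the extension, which gives (1). By \eqref{eqLip}, replacing $\alpha$ with $\beta$ changes the quotient in \eqref{eqDec} by at most $4d(\alpha,\beta)$, which gives (2).

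For (3), let $\alpha$ depend on $x|_W$ with $W$ finite. For large $k$ the set $P_k^{-1}Q_k$ misses $WW^{-1}$, so $P_kW\cap Q_kW=\emptyset$. Then $\alpha_{P_k}$ and $\alpha_{Q_k}$ are independent, and (2) applies.
\end{proof}

\subsection{Linear horseshoes}\label{subsec:horse}
Let $A=\bigoplus_{i\ge1}Z_i\le G$, where $Z_i$ is cyclic of prime order $q_i\ne p$. The ring $\F_pA$ is commutative. We order its idempotents by $e\le e'$ if $ee'=e$. For a finite subgroup $C\le A$, put
\[
e_C=|C|^{-1}\sum_{c\in C}c .
\]
Each idempotent $e$ lies in $\F_pK$ for some finite subgroup $K\le A$, and we define
\[
\rk(e)=\dim(e\,\F_pK)/|K|.
\]
This number does not depend on $K$, and the operator $x\mapsto e*x$ on $\F_p^K$ has rank $\rk(e)|K|$. The function $\rk$ is additive on orthogonal idempotents, and $\rk(e_C)=1/|C|$. It is multiplicative on idempotents supported on subgroups with trivial intersection.

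The \emph{linear horseshoe} of $e$ is the linear subshift
\[
Y(e)=\{x\in\F_p^G:\ e*x=x\}.
\]
Its points are obtained by choosing freely, on each left coset of $K$, a word of a code of dimension $\rk(e)|K|$. Hence its finitely supported points are dense. Computing along the F{\o}lner sets $F_nK$ gives
\begin{equation}\label{eqEnt}
h(Y(e))=\rk(e)\log p .
\end{equation}
If $e\le e'$, then $Y(e)\subseteq Y(e')$.

\begin{lemma}\label{lemBracket}
Let $b\le a$ be idempotents, let $\rk(b)\le\tau\le\rk(a)$, and let $\delta>0$. There are idempotents $b\le b'\le a'\le a$ with $\rk(b')\le\tau\le\rk(a')\le\rk(b')+\delta$.
\end{lemma}

\begin{proof}
We may assume $a\neq b$. Put $A_n=Z_1\cdots Z_n$, with $n$ so large that $a,b\in\F_pA_n$ and $2^{1-n}\le\delta$. By Maschke's theorem $\F_pA_n$ is a product of fields, each generated by roots of unity whose orders are among $q_1,\dots,q_n$. The degree of each field divides $\operatorname{lcm}(q_1-1,\dots,q_n-1)$, which is at most
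\[
2\prod_{i\le n,\ q_i\text{ odd}}\frac{q_i-1}{2}\le2^{1-n}|A_n| .
\]
So $a-b$ is a sum of orthogonal idempotents of rank at most $\delta$. Add them to $b$ one at a time, and take two consecutive partial sums whose ranks enclose $\tau$.
\end{proof}

\section{Entropy realization by non-Bernoulli linear subshifts}\label{sec:A}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $A\le G$ be as in Section \ref{subsec:horse}, and put $\eta=h/\log p\in(0,1)$. Fix a $d$-dense sequence $\alpha^1,\alpha^2,\dots$ of observables of $\mathbf Z$. We choose finite subgroups $E,C_1,D_1,C_2,D_2,\dots$ of $A$, each a product of summands $Z_i$ not used before.

\textbf{Step (0).} Choose $E$ with $1/|E|<\min\{\eta,1-\eta\}$. Put $b_0=0$ and $a_0=r_0=e_E$.

\textbf{Step (k).} Choose $C_k$ with $|C_k|\ge2^{k+1}$, and put $P_k=C_1\cdots C_k$. Since $\mathbf Z$ is mixing, $I(\alpha^i_{P_k};\alpha^i_{gP_k})\to0$ as $g\to\infty$. We can therefore choose an unused summand $D_k$, with generator $d_k$, such that $Q_k=d_kP_k=P_kd_k$ satisfies
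\begin{equation}\label{eqMix}
I(\alpha^i_{P_k};\alpha^i_{Q_k})\le1\qquad(1\le i\le k).
\end{equation}
Split $r_{k-1}$ into three orthogonal idempotents:
\[
r_{k-1}=r_{k-1}e_{C_k}\;+\;r_{k-1}(1-e_{C_k})e_{D_k}\;+\;r_{k-1}(1-e_{C_k})(1-e_{D_k}).
\]
We add the first to the inner horseshoe, leave the second undecided, and remove the third from the outer horseshoe. That is, we put
\[
b_k=b_{k-1}+r_{k-1}e_{C_k},\qquad r_k=r_{k-1}(1-e_{C_k})e_{D_k},\qquad a_k=b_k+r_k .
\]
Then
\[
b_{k-1}\le b_k\le a_k\le a_{k-1}\le e_E,\qquad \rk(r_k)\le\rk(e_{D_1\cdots D_k})\le2^{-k}.
\]

\textbf{The limit.} The ranks of $a_k$ and $b_k$ have a common limit $\lambda\le1/|E|$. By the choice of $E$, the number $\tau=\eta-\lambda$ lies between $0$ and $\rk(1-e_E)$. Repeated use of Lemma \ref{lemBracket} gives idempotents
\[
b_1'\le b_2'\le\dots\le a_2'\le a_1'\le1-e_E
\]
whose ranks tend to $\tau$. Define the linear subshift
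\[
X=\overline{\bigcup_{k\ge1}Y(b_k+b_k')}\ \subseteq\ \bigcap_{k\ge1}Y(a_k+a_k').
\]
By \eqref{eqEnt}, the entropies of the inner and the outer horseshoes both tend to $(\lambda+\tau)\log p=h$. This proves item (1). Finitely supported points are dense in each inner horseshoe, hence in $X$. So Lemma \ref{lemCPE} proves item (2).

By \eqref{eqMix} and Lemma \ref{lemDec}(2), $\mathbf Z$ decouples along $(P_k,Q_k)$. To prove item (3), it remains to show that $X$ does not. For $x\in X$ write $y=e_E*x$, and consider the observable $\alpha(x)=y(1)$, for which $\alpha_g(x)=y(g)$. Put $u_0=1$ and
\[
u_k=\prod_{j=1}^k(1-e_{C_j})\in\F_pP_k,\qquad\text{so that}\qquad \rk(u_k)=\prod_{j=1}^k\Bigl(1-\frac1{|C_j|}\Bigr)\ge\frac12 .
\]

\begin{claim}
The block $y|_{P_k}$ is uniformly distributed on $\F_p^{P_k}$.
\end{claim}

\begin{proof}[Proof of the claim]
It suffices to show that the homomorphism $x\mapsto y|_{P_k}$ is onto. Let $\phi\in\F_p^{P_k}$ and $R=ED_1\cdots D_kC_{k+1}$. Define $x(gs)=\phi(g)$ for $g\in P_k$ and $s\in R$, and $x=0$ outside $P_kR$. Then $x$ is fixed by $e_E,e_{D_1},\dots,e_{D_k}$ and $e_{C_{k+1}}$. Hence $r_j*x=u_j*x$ for $j\le k$, and $u_{k+1}*x=0$. It follows that
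\[
b_{k+1}*x=\sum_{j=1}^{k+1}(u_{j-1}e_{C_j})*x=\sum_{j=1}^{k+1}(u_{j-1}-u_j)*x=x .
\]
Thus $x\in Y(b_{k+1})\subseteq X$, and $y|_{P_k}=x|_{P_k}=\phi$.
\end{proof}

Now let $x\in X$ be arbitrary. Since $x\in Y(a_k+a_k')$ and $e_E(a_k+a_k')=a_k$, we have $y=a_k*x$. Moreover $u_kb_k=0$, because $u_ke_{C_j}=0$ for $j\le k$. Also $(1-d_k)r_k=0$, because $d_ke_{D_k}=e_{D_k}$. Hence $(1-d_k)u_ka_k=0$, which means that
\[
(u_k*y)(g)=(u_k*y)(gd_k)\qquad\text{for all }g\in G .
\]
So $\xi=(u_k*y)|_{P_k}$ is both a function of $y|_{P_k}$ and a function of $y|_{Q_k}$. By the claim, $\xi$ is uniform on a space of dimension $\rk(u_k)|P_k|$. Now \eqref{eqCommon} gives
\[
I(\alpha_{P_k};\alpha_{Q_k})\ge\tfrac12|P_k|\log p\qquad\text{for every }k .
\]
By Lemma \ref{lemDec}(1), $X$ is not a factor of $\mathbf Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corA}]
Consider the mixing, non-Bernoulli linear subshifts of $\F_p^G$ with CPE and entropy $h$. Suppose they form at most countably many isomorphism classes, possibly none. Let $\mathbf Z$ be the product of one representative of each class and the Bernoulli shift $[0,1]^G$. This action is mixing, and every Bernoulli shift is a factor of it. The subshift given by Theorem \ref{thmA} is then non-Bernoulli and belongs to none of the classes, a contradiction.
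\end{proof}

\part{Actions of finite type}

\section{Preliminary}\label{sec:pre2}

\subsection{Lamps on edges}
Let $\mathcal E$ be the edge set of the square lattice $\Z^2$. For the edge $\ell=\{v,v+t_i\}$ put $c_\ell=vc_iv^{-1}\in L$. Then
\[
L=A\rtimes\Z^2,\qquad A=\bigoplus_{\ell\in\mathcal E}\langle c_\ell\rangle .
\]
For a finite set $B\subseteq\mathcal E$, let $A_B$ be the subgroup generated by the $c_\ell$ with $\ell\in B$.

We view $x\in\F_2^L$ as a family of functions $x_v\in\F_2^A$, indexed by $v\in\Z^2$, by setting $x_v(a)=x(av)$. For $g=av$ we have $gc_i=ac_\ell v$ with $\ell=\{v,v+t_i\}$. So for $G=L$ the relations of Theorem \ref{thmB} read
\begin{equation}\label{eqEdge}
(1+c_\ell)*(x_v+x_w)=0\qquad\text{for every edge }\ell=\{v,w\},
\end{equation}
where $*$ is taken in the group $A$.

\subsection{Percolation}
In $\F_2A$, the elements $e_\ell=1+c_\ell+c_\ell^2$ and $1-e_\ell=c_\ell(1+c_\ell)$ are idempotents of ranks $1/3$ and $2/3$. For a finite set $B\subseteq\mathcal E$ and $\omega\subseteq B$, put
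\[
\pi_\omega=\prod_{\ell\in\omega}(1-e_\ell)\prod_{\ell\in B\setminus\omega}e_\ell\in\F_2A_B .
\]
These idempotents are pairwise orthogonal, and
\begin{equation}\label{eqPerc}
\rk(\pi_\omega)=(2/3)^{|\omega|}(1/3)^{|B\setminus\omega|}.
\end{equation}
This is the probability that $\omega$ is the set of open edges in $B$, for bond percolation with parameter $2/3$.

The critical parameter of bond percolation on $\Z^2$ is $1/2$. At parameter $2/3$ there is almost surely a unique infinite cluster, and it contains the origin with some probability $\theta>0$. The Harris--FKG inequality then gives
\begin{equation}\label{eqTwoPoint}
\Prob(0\text{ and }v\text{ are joined by an open path})\ge\theta^2\qquad\text{for all }v\in\Z^2 .
\end{equation}
See \cite[Chapters 2, 8 and 11]{Gri} for these facts.

\section{Non-Bernoulli actions of finite type}\label{sec:B}

\begin{proof}[Proof of Theorem \ref{thmB}]
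Let $X_L\subseteq\F_2^L$ be the set of solutions of \eqref{eqEdge}. Each relation defining $X$ involves a single left coset of $L$. So $X$ is a product of copies of $X_L$, one for each coset.

\textbf{Step (1): completely positive entropy.} By Lemma \ref{lemCPE}, it suffices to show that finitely supported points are dense in $X_L$. Let $x\in X_L$ and let $\Lambda\subseteq\Z^2$ be a finite box. Let $B$ be the set of edges with both ends in $\Lambda$, and $B'$ the set of edges with exactly one end in $\Lambda$. Define
\[
z_v(aa')=x_v(a)\qquad(v\in\Lambda,\ a\in A_B,\ a'\in A_{B'}),
\]
and let $z$ vanish elsewhere. We check \eqref{eqEdge} for $z$ at an edge $\ell=\{v,w\}$.
\begin{itemize}
\item If $\ell\in B$, the relation is inherited from $x$.
\item If $\ell\in B'$, both $z_v$ and $z_w$ are invariant under $c_\ell$, so both are annihilated by $1+c_\ell$.
\item Otherwise $z_v=z_w=0$.
\end{itemize}
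Thus $z$ is a finitely supported point of $X_L$ which agrees with $x$ on $A_B\Lambda$. These sets exhaust $L$ as $\Lambda\nearrow\Z^2$.

\textbf{Step (2): shared information.} Let $v_k=(k,0)$. By \eqref{eqTwoPoint} there is a finite set $B_k\subseteq\mathcal E$ such that $0$ and $v_k$ are joined by an open path within $B_k$ with probability at least $\theta^2/2$. Let $\kappa_k$ be the sum of the $\pi_\omega$ over all $\omega\subseteq B_k$ that contain a path from $0$ to $v_k$. By \eqref{eqPerc}, it is an idempotent with $\rk(\kappa_k)\ge\theta^2/2$.

Let $x\in X$, and define $x_v$ from $x|_L$. If $\ell=\{v,w\}\in\omega$, then $\pi_\omega$ is a multiple of $1+c_\ell$, so $\pi_\omega*x_v=\pi_\omega*x_w$ by \eqref{eqEdge}. Following a path and then summing over $\omega$, we obtain
\[
\kappa_k*x_0=\kappa_k*x_{v_k}.
\]
Put $P_k=A_{B_k}$ and $Q_k=A_{B_k}v_k$. Then $\xi=(\kappa_k*x_0)|_{P_k}$ is both a function of $x|_{P_k}$ and a function of $x|_{Q_k}$.

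For every $\phi\in\F_2^A$, the constant family $x_v=\phi$ satisfies \eqref{eqEdge}. Hence $x|_{P_k}$ is uniform on $\F_2^{P_k}$, and $\xi$ is uniform on a space of dimension $\rk(\kappa_k)|P_k|$. For the observable $\alpha(x)=x(1)$, inequality \eqref{eqCommon} gives
\[
I(\alpha_{P_k};\alpha_{Q_k})\ge\tfrac12\theta^2|P_k|\log2 .
\]
So $X$ does not decouple along $(P_k,Q_k)$. The sets $P_k^{-1}Q_k\subseteq Av_k$ are pairwise disjoint. By Lemma \ref{lemDec}, $X$ is not a factor of a Bernoulli shift.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
Let $G_0$ be a finitely presented metabelian group containing $L$, and let $X$ be the subshift of Theorem \ref{thmB} over $G_0$. Identify $\F_2$ with the subgroup of order two of $\T$. Then
\[
X=\{x\in\T^{G_0}: f_j*x=0\text{ for }j=1,2,3\},
\]
where $f_1=(1-c_1)(1-t_1)$, $f_2=(1-c_2)(1-t_2)$ and $f_3=2$.

Put $G=G_0\times S_5$. For $1\le j\le5$, let $\sigma_j\in\Z S_5$ be the sum of the permutations sending $5$ to $j$, so that $s\sigma_j=\sigma_{s(j)}$ for $s\in S_5$. Define
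\[
f=\sum_{j=1}^3f_j(\sigma_j-\sigma_4).
\]
For $j\le3$, the transposition $(j\,5)$ gives $(1-(j\,5))f=f_j(\sigma_j-\sigma_5)$. It follows that the left ideal $\Z Gf$ is spanned, as a left $\Z G_0$-module, by the elements $f_j(\sigma_k-\sigma_5)$ with $j\le3$ and $k\le4$. Therefore $x\in X_f$ if and only if the four functions $((\sigma_k-\sigma_5)*x)|_{G_0}$ belong to $X$.

The $\sigma_j$ have disjoint supports and coefficients $1$, so the four elements $\sigma_k-\sigma_5$ extend to a basis of $\Z S_5$. Regard $\T^G$ as $(\T^{120})^{G_0}$ and make this change of basis at each site. It identifies $X_f$, equivariantly for $G_0$, with
\[
X^4\times(\T^{116})^{G_0},
\]
and it preserves finite supports. By Step (1) above and Lemma \ref{lemCPE}, $X_f$ has CPE. If $X_f$ were Bernoulli, its restriction to $G_0$ would be Bernoulli and would have $X$ as a factor. This contradicts Theorem \ref{thmB}.
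\end{proof}

\part{The Bernoulli criterion}

\section{Preliminary}\label{sec:pre3}

We use three results from the literature.

\begin{theorem}[\cite{OW80}]\label{thmHyp}
Modulo a null set, the orbit equivalence relation of a free probability-measure-preserving action of a countable amenable group is an increasing union of Borel equivalence relations with finite classes.
\end{theorem}

\begin{theorem}[\cite{OW87}]\label{thmFactor}
Every factor of a Bernoulli action of a countably infinite amenable group is Bernoulli.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2 and Section 6]{CL}}]\label{thmCL}
An expansive algebraic action of a polycyclic-by-finite group with completely positive entropy has weak specification.
\end{theorem}

\section{Mean specification and the Bernoulli property}\label{sec:C}

\begin{proof}[Proof of Theorem \ref{thmC}]
\textbf{Necessity.} Let $\Phi:B^G\to X$ be equivariant and send $\nu^G$ to Haar measure. Given $\ve>0$, choose a finite set $K\ni1$ and a measurable map $\Psi:B^G\to X$, depending only on the coordinates in $K$, such that $\E\,\rho(\Phi,\Psi)\le\ve/4$.

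Let $F_1K,\dots,F_mK$ be pairwise disjoint. On the compact group $X^m$ define
\[
N(x_1,\dots,x_m)=\min_{y\in X}\sum_{i=1}^m\rho_{F_i}(y,x_i).
\]
This function is continuous. It is subadditive because each $\rho_{F_i}$ is translation invariant.

Let $\xi^0,\dots,\xi^m$ be independent with law $\nu^G$. Let $\xi$ equal $\xi^i$ on $F_iK$ for $i\geq1$, and $\xi^0$ elsewhere. Then $\xi$ also has law $\nu^G$. For $g\in F_i$ we have $\Psi(g^{-1}\xi)=\Psi(g^{-1}\xi^i)$, and hence
\[
\E\,\rho\bigl(g^{-1}\Phi(\xi),g^{-1}\Phi(\xi^i)\bigr)\le\ve/2 .
\]
The tuple $(\Phi(\xi^1),\dots,\Phi(\xi^m))$ is Haar distributed on $X^m$, so $\int N\le\frac\ve2\sum_i|F_i|$. For every $\mathbf x\in X^m$, subadditivity now gives
\[
N(\mathbf x)\le\int\bigl(N(\mathbf x-\mathbf u)+N(\mathbf u)\bigr)\,d\mathbf u\le\ve\sum_i|F_i| ,
\]
which is \eqref{eqMS}.

\medskip
\textbf{Sufficiency.} By Theorem \ref{thmFactor}, it suffices to exhibit $X$ as a factor of the Bernoulli shift with base $[0,1]\times X^{\mathbb N}$, where the base carries the product of Lebesgue and Haar measures. Write a point of this shift as $\omega=(\xi,\zeta_1,\zeta_2,\dots)$, with $\xi\in[0,1]^G$ and $\zeta_k\in X^G$. Let $K_k$ be given by Definition \ref{defMS} for $\ve=2^{-k}$.

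Apply Theorem \ref{thmHyp} to $[0,1]^G$. It yields partitions $\Pi_1(\xi),\Pi_2(\xi),\dots$ of $G$ into finite cells, each refining the next, with $\Pi_k(g\xi)=g\Pi_k(\xi)$. Almost surely every finite set eventually lies in one cell. After passing to a subsequence,
\begin{equation}\label{eqCell}
\Prob(K_k\text{ is not contained in one cell of }\Pi_k)\le2^{-k}.
\end{equation}
The \emph{root} $g_T$ of a cell $T$ is the point of $T$ at which $\xi$ is smallest. For $T\in\Pi_k$ put $z^k_T=g_T\,\zeta_k(g_T)\in X$. We construct points $u_T^k\in X$, for $T\in\Pi_k$, with two properties.
\begin{enumerate}
\item[(a)] Given $\xi$, the point $u^k_T$ is Haar distributed and depends only on the variables $\zeta_j(g)$ with $j\le k$ and $g\in T$.
\item[(b)] $u^k_{gT}(g\omega)=g\,u^k_T(\omega)$ for all $g\in G$.
\end{enumerate}

\textbf{Step (1).} Put $u^1_T=z^1_T$.

\textbf{Step (k+1).} Let $T\in\Pi_{k+1}$ be the union of the cells $T_1,\dots,T_m\in\Pi_k$, ordered by the values of $\xi$ at their roots. Put $F_i=\{g: gK_k\subseteq T_i\}$. The sets $F_iK_k$ are pairwise disjoint.

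Condition \eqref{eqMS} with $\ve=2^{-k}$ defines a closed subset of $X^m\times X$ which projects onto $X^m$. So there is a Borel map $y_T:X^m\to X$ selecting a solution. We fix such a selector for each of the countably many possible tuples $(g_T^{-1}F_1,\dots,g_T^{-1}F_m)$, and obtain $y_T$ by conjugating it with $g_T$. Define
\[
u_T^{k+1}=z_T^{k+1}+y_T\bigl(u^k_{T_1}-z_T^{k+1},\dots,u^k_{T_m}-z_T^{k+1}\bigr).
\]
Property (b) holds by construction.

Given $\xi$, the points $u^k_{T_1},\dots,u^k_{T_m},z^{k+1}_T$ are independent and Haar distributed. Hence the tuple of differences $(u^k_{T_i}-z_T^{k+1})_i$ is independent of $z_T^{k+1}$. So $u_T^{k+1}$ is Haar distributed,which proves (a). By translation invariance of the $\rho_{F_i}$,
\begin{equation}\label{eqStep}
\sum_{i=1}^m\rho_{F_i}\bigl(u_T^{k+1},u^k_{T_i}\bigr)\le2^{-k}|T| .
\end{equation}

\textbf{The limit.} Let $\Phi_k(\omega)=u^k_T(\omega)$, where $T\in\Pi_k$ is the cell containing $1$. By (b), $\Phi_k(g^{-1}\omega)=g^{-1}u^k_{T'}(\omega)$, where $T'\in\Pi_k$ is the cell containing $g$.

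Averaging over the classes of a finite measure-preserving equivalence relation preserves integrals. Thus $\E\,\rho(\Phi_{k+1},\Phi_k)$ equals the expected average of $\rho(\Phi_{k+1}(g^{-1}\omega),\Phi_k(g^{-1}\omega))$ over the points $g$ of the cell of $1$ in $\Pi_{k+1}$. The points of $\bigcup_iF_i$ contribute at most $2^{-k}$, by \eqref{eqStep}. The expected proportion of the other points is the probability in \eqref{eqCell}, by the same averaging principle. Therefore
\[
\E\,\rho(\Phi_{k+1},\Phi_k)\le2^{1-k}.
\]
So $\Phi_k$ converges almost surely to a map $\Phi$, whose law is Haar measure by (a). Each $g\in G$ eventually lies in the cell of $1$, and then $\Phi_k(g^{-1}\omega)=g^{-1}\Phi_k(\omega)$. Hence $\Phi$ is equivariant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Weak specification implies mean specification, so item (1) follows from Theorems \ref{thmCL} and \ref{thmC}.

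For item (2), use the metric $\rho(x,y)=\sum_s\gamma_s\|x(s)-y(s)\|$. Here $\gamma_s>0$, $\sum_s\gamma_s=1$, and $\|\cdot\|$ is the distance to $0$ in $\T$. Given $\ve>0$, choose finite sets $W$ and $V$ containing $1$ such that
\[
\sum_{s\notin W}\gamma_s\le\ve/2,\qquad\sum_{s\notin V}w_s^2\le\ve^2/4 .
\]
Put $K=WV(\operatorname{supp}f\cup\{1\})$.

Let $F_1K,\dots,F_mK$ be pairwise disjoint, and let $x_1,\dots,x_m\in X_f$. Choose $\tilde x:G\to\R$ which reduces modulo $1$ to $x_i$ on $F_iK$ and vanishes elsewhere. The function $v=f*\tilde x$ is finitely supported, and it is integer-valued on each $F_iWV$.

Round $v$ at random. That is, choose independent integers $z(g)\in\{\lfloor v(g)\rfloor,\lceil v(g)\rceil\}$ with $\E z(g)=v(g)$. Then $z$ is finitely supported and $f*(w*z)=z$. So the reduction $y$ of $w*z$ modulo $1$ lies in $X_f$. Since $w*v=\tilde x$, we have
\[
w*z-\tilde x=w*(z-v).
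\]
The variables $z(g)-v(g)$ are independent, centered and bounded by $1$, and they vanish on each $F_iWV$. For $g\in F_iW$ it follows that
\[
\E\,\|y(g)-x_i(g)\|^2\le\sum_{s\notin V}w_s^2\le\ve^2/4 .
\]
Hence $\E\,\rho(g^{-1}y,g^{-1}x_i)\le\ve$ for all $g\in F_i$, and some outcome of the rounding satisfies \eqref{eqMS}. By Theorem \ref{thmC}, $X_f$ is Bernoulli.
\end{proof}

\end{document}
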